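\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\ini}{in}
\newcommand{\y}{\bm{y}}
\newcommand{\vm}{\bm{m}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}

\title{A linear bound for the dimension of the algebra\\ generated by commuting matrices}
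\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the dimension of the algebra generated by $d$ commuting $n\times n$ matrices over a field. It is at most $n$ for $d\le 2$ and can exceed $n$ for $d\ge 4$; the case $d=3$ is Gerstenhaber's problem.
We prove that, for $d\ge2$, it is smaller than $c_d\,n$, where $c_d=\Gamma(d)/\Gamma(\frac{d+1}{2})^2$. In particular, three commuting matrices generate an algebra of dimension at most $2n-1$.
We also prove that $\ell(R/\Ann M)\le 2^d\,\ell(M)$ for every module of finite length over a local ring of embedding dimension $d$, which answers a question of Bergman.
We regard the algebra as the zero-dimensional projection of a bihomogeneous system, compare it with the generic fiber of that system, and sharpen the comparison by taking tensor powers.
The same method shows that every Gorenstein quotient of a commutative algebra of $n\times n$ matrices has dimension at most $n$, and gives a sharp bound in terms of the socle.
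Whether $2n-1$ can be replaced by $n$ remains open.
\end{abstract}

\section{Introduction}

Commuting matrices are the standard way of encoding a finite set of points with multiplicities. Two numbers measure such an encoding: the size of the matrices and the dimension of the algebra that they generate. They agree for the multiplication matrices of a zero-dimensional ideal, but in general the second one can be larger. We show that, for a fixed number of matrices, it is larger by at most a constant factor.

We first explain the difficulty, and the observation from which we start, on a familiar computation.

\paragraph{Computing minimal polynomials}
To find the minimal polynomial of an $n\times n$ matrix $X$, we may take a generic vector $\vm$ and look for the first linear relation among $\vm, X\vm, X^2\vm,\dots$. These vectors lie in a space of dimension $n$, so $\dim k[X]\le n$.

For commuting matrices $X_1,\dots,X_d$, the relations among the vectors $X^\alpha\vm$ still form an ideal of colength at most $n$. However, they need not be relations among the matrices. For $h\geq 1$, consider the algebra
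\begin{equation}\label{eq:schur}
A_h:=\left\{\begin{pmatrix}\lambda\, \mathrm{Id}&0\\ Y&\lambda\, \mathrm{Id}\end{pmatrix} : \lambda\in k,\ Y\in k^{h\times h}\right\}\subset k^{2h\times 2h}.
\end{equation}
It is commutative, it has $h^2$ generators, and its dimension is $h^2+1$. A generic vector only generates a subspace of dimension $h+1$. Already for $h=2$ we get four commuting $4\times4$ matrices that generate an algebra of dimension $5$.

In this example, any two matrices that annihilate the generic vector have product zero. This turns out to hold always, and it is enough to give a linear bound. Most of our work goes into improving the constant.

\paragraph{Problem statement}
Let $X_1,\dots,X_d$ be commuting $n\times n$ matrices and let $A=k[X_1,\dots,X_d]$. The following two questions are the subject of this paper.
\begin{itemize}
\item Is $\dim A/n$ bounded in terms of $d$ alone? More generally, is the ratio of lengths $\ell(R/\Ann M)/\ell(M)$ bounded, for modules of finite length over local rings whose maximal ideal has $d$ generators? This was asked by Bergman \cite{Bergman}.
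\item For $d=3$, how large can $\dim A/n$ be? Gerstenhaber's problem asks whether it is always at most $1$.
\end{itemize}
We settle the first question. For the second, we prove that the ratio is smaller than $2$. We do not decide whether it can exceed $1$.

\paragraph{Context and contributions}
For $d=2$, the inequality $\dim A\le n$ is Gerstenhaber's theorem \cite{Gerstenhaber}. It also follows from the irreducibility of the variety of commuting pairs \cite{MT}, and it has algebraic proofs \cite{BH,Wadsworth}. The variety of commuting triples is reducible for large $n$ \cite{Guralnick}, so the geometric argument does not extend. For $d=3$, the inequality is known in special cases: for $n\le 10$ in characteristic zero \cite{Sivic}, when one of the matrices is $2$-regular \cite{NS}, and for certain extensions of cyclic modules \cite{RS}; see \cite{HO} for a discussion. With no restriction on $d$, the optimal bound is $\lfloor n^2/4\rfloor+1$ \cite{Schur,Jacobson}. We know of no earlier bound that is linear in $n$ for all triples.

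A related point of view appears in the work of Bender, Bus\'e, Checa and Tsigaridas \cite{BBCT}. They attach commuting matrices to a bihomogeneous system whose projection to the first factor is finite. They show that the algebra of these matrices is the coordinate ring of a scheme containing the projection, and they compute its standard monomials. Our construction goes in the other direction. From commuting matrices we build a bihomogeneous system whose projection has coordinate ring $A$. Its generic fiber over the \emph{second} factor has degree at most $n$, and it controls the standard monomials of $A$. We obtain the following results, in every characteristic.
\begin{itemize}
\item For $d\ge2$ we have $\dim A<c_d\,n$, where
\begin{equation}\label{eq:cd}
c_d:=\frac{\Gamma(d)}{\Gamma\big(\frac{d+1}{2}\big)^2},\qquad c_3=2,\quad c_4=\frac{32}{3\pi},\quad c_{2j+1}=\binom{2j}{j}
\end{equation}
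(Theorem~\ref{thm:main}). Exponential growth in $d$ is unavoidable (Example~\ref{ex:4}).
\item Over any local ring whose maximal ideal has $d$ generators, $\ell(R/\Ann M)\le 2^d\ell(M)$ (Theorem~\ref{thm:local}).
\item Every Gorenstein quotient of $A$ has dimension at most $n$, whatever $d$ is (Corollary~\ref{cor:gor}).
\item If $A$ is local of socle dimension $t$, then $\dim A\le\frac{t+1}{2\sqrt t}\,n$ (Theorem~\ref{thm:type}). This is sharp when $t$ is a square. It complements Gulliksen's theorem \cite{Gulliksen} that $\dim A\le n$ when $t\le 3$.
\end{itemize}

Several of our tools are borrowed. The differentiation in Theorem~\ref{thm:fiber} is a form of a classical fact on linear spaces of matrices: every member maps the kernel of a generic member into its image; see \cite{Flanders}. We quote the characterization of spaces of matrices of full noncommutative rank (Theorem~\ref{thm:nc}), and we use a Harder--Narasimhan filtration. Decomposing a tensor power according to types of words is standard in the theory of Strassen's support functionals \cite{Strassen}, where sums over Harder--Narasimhan factors also occur \cite{ALP}. Lemma~\ref{lem:BM} is an analogue for colengths of the Minkowski inequalities in \cite{Teissier,KT}, and its proof follows the usual proof of the Pr\'ekopa--Leindler inequality.

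\paragraph{Organization of the paper}
In Section~\ref{sec:fiber}, we attach bihomogeneous systems to commuting matrices and study the generic fiber.
In Section~\ref{sec:hankel}, we deduce a bound for the ranks of Hankel forms.
In Section~\ref{sec:width}, we introduce the width of an algebra and prove that it is at most $n$.
In Section~\ref{sec:bounds}, we compare the width with the dimension and prove the main results.
In Section~\ref{sec:grobner}, we draw a consequence for the computation of Gr\"obner bases.

\paragraph{Notation}
Let $k$ be a field and $S:=k[x_1,\dots,x_d]$. Rings are commutative and unital, and $\ell$ denotes length. The letter $A$ stands for a nonzero finite-dimensional $k$-algebra, unless we say otherwise, and $A^*$ is its dual. Having a faithful $A$-module of dimension $n$ is the same as realizing $A$ as an algebra of $n\times n$ matrices. Tensor products are over $k$ unless indicated. For subspaces $U,V\subset A$, we write $UV=0$ if $uv=0$ for all $u\in U$ and $v\in V$. The direct sum of $t$ copies of $U$ is $U^{\oplus t}$.

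\section{Multiplication maps and generic fibers}\label{sec:fiber}

We recall the construction of \cite[Sections 2 and 3]{BBCT}. Let $\cI$ be a bihomogeneous ideal of $R=k[x_0,\dots,x_d,\y]$. A bidegree $(a,b)$ is \emph{admissible}, with admissible form $x_0$, if $\cI$ is generated in bidegrees at most $(a,b)$ and the Hilbert functions satisfy
\[
\HF_{R/\cI}(a,b)=\HF_{R/\cI}(a+1,b),\qquad \HF_{R/(\cI,x_0)}(a,b)=0 .
\]
Multiplication by $x_0$ is then an isomorphism $(R/\cI)_{a,b}\to(R/\cI)_{a+1,b}$. Composing its inverse with multiplication by $x_1,\dots,x_d$ gives commuting endomorphisms of $(R/\cI)_{a,b}$, the \emph{multiplication maps}. The ideal of polynomial relations among them is the dehomogenization of
\[
J_b:=(\cI:\langle\y\rangle^b)\cap k[x_0,\dots,x_d].
\]

Our problem is equivalent to bounding the degree of $J_b$ by the Hilbert function, because of the following observation.

\begin{proposition}\label{prop:realize}
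Any commuting $n\times n$ matrices $X_1,\dots,X_d$ are the multiplication maps of a bihomogeneous ideal at an admissible bidegree.
\end{proposition}

\begin{proof}
Let the matrices act on the span $M$ of $y_1,\dots,y_n$, and let $\cI$ be generated by the forms $x_iy_j-x_0X_i(y_j)$. As the matrices commute, the surjection $R_{a,1}\to M$ given by $f\,y_j\mapsto f(1,X_1,\dots,X_d)\,y_j$ vanishes on $\cI_{a,1}$. Every element of $R_{a,1}$ is congruent modulo $\cI$ to an element of $x_0^aM$. Hence $(R/\cI)_{a,1}\cong M$ for all $a\geq 0$, the bidegree $(1,1)$ is admissible, and the multiplication maps are the $X_i$.
\end{proof}

To bound this degree, we pass to a second system with the same projection. We define it over any ring, as we will need this for Theorem~\ref{thm:local}.

\begin{definition}
Let $A$ be any ring and $M$ a faithful $A$-module generated by $m_1,\dots,m_g$. The \emph{generic vector} is $\vm:=y_1m_1+\dots+y_gm_g\in M[\y]$, and the \emph{ideal of recurrences} is
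\[
\cK:=\{f\in A[\y] : f\,\vm=0\}.
\]
\end{definition}

\begin{remark}
The ideal $\cK$ is homogeneous in $\y$, and $\cK\cap A=0$. Thus, for $A=k[X_1,\dots,X_d]$, its preimage in $S[\y]$ defines a subscheme of $\mathbb A^d\times\mathbb P^{g-1}$ with finite projection to $\mathbb A^d$. Its part of degree $0$ in $\y$ is the ideal of relations among the $X_i$.
\end{remark}

The next theorem limits how far this system is from being a product.

\begin{theorem}\label{thm:fiber}
The ideal of recurrences satisfies $\cK^2=0$.
\end{theorem}

\begin{proof}
Let $f,f'\in\cK$. Differentiating the identity $f\,\vm=0$ in $M[\y]$ with respect to $y_i$, we get
\[
f\,m_i=-\frac{\partial f}{\partial y_i}\,\vm .
\]
Multiplying by $f'$ gives $f'f\,m_i=0$. So every coefficient of $f'f$ annihilates $m_1,\dots,m_g$, and is zero because $M$ is faithful.
\end{proof}

We apply this to the generic fiber over the second factor.

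\begin{corollary}\label{cor:fiber}
Let $A$ be a $k$-algebra with a faithful module $M$ of dimension $n$. There are a field extension $K$ of $k$ and an ideal $I\subset A\otimes K$ such that $I^2=0$ and $\dim_K(A\otimes K)/I\le n$.
\end{corollary}

\begin{proof}
Take $K=k(\y)$. The ring $A\otimes K$ is a localization of $A[\y]$, and we let $I$ be the extension of $\cK$. Then $I^2=0$, and $(A\otimes K)/I$ is isomorphic to the submodule of $M\otimes K$ generated by $\vm$.
\end{proof}

\begin{example}\label{ex:1}
Consider the algebra $A_2$ in \eqref{eq:schur}, acting on $k^4$. Let $x_{ij}$ be the element with $\lambda=0$ whose block $Y$ has a single $1$ in position $(i,j)$. For $\vm=(y_1,\dots,y_4)$, the ideal $I$ is spanned by $y_2x_{11}-y_1x_{12}$ and $y_2x_{21}-y_1x_{22}$. The generic fiber has degree $3$, while the projection has degree $5$.
\end{example}

\section{Hankel forms}\label{sec:hankel}

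Corollary~\ref{cor:fiber} does not involve the number of generators of $A$, so we lose nothing by applying it to tensor powers. To profit from this we need a quantity that is multiplicative.

\begin{definition}
Let $\Phi=(\varphi_{ij})$ be a $t\times t'$ matrix with entries in $A^*$. Its \emph{Hankel form} is
\[
H_\Phi:A^{\oplus t}\times A^{\oplus t'}\to k,\qquad H_\Phi(u,v):=\sum_{i,j}\varphi_{ij}(u_iv_j).
\]
\end{definition}

As $A$ is commutative, $H_{\Phi^\top}$ is the transpose of $H_\Phi$. If $\Psi$ is a matrix with entries in $B^*$, for a second algebra $B$, then the Kronecker product $\Phi\otimes\Psi$ has entries in $(A\otimes B)^*$, and $H_{\Phi\otimes\Psi}=H_\Phi\otimes H_\Psi$.

\begin{theorem}\label{thm:hankel}
If $A$ has a faithful module of dimension $n$, then every $t\times t'$ matrix $\Phi$ with entries in $A^*$ satisfies
\[
\rk H_\Phi\le\sqrt{tt'}\;n .
\]
\end{theorem}

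We first prove a weaker estimate, which we then amplify.

\begin{lemma}\label{lem:weak}
Under the same hypotheses, $\rk H_\Phi\le (t+t')\,n$.
\end{lemma}

\begin{proof}
Take $K$ and $I$ as in Corollary~\ref{cor:fiber}. Extending scalars to $K$ does not change the rank. Since $I^2=0$, the extended form vanishes on $I^{\oplus t}\times I^{\oplus t'}$. Its rank is therefore at most the sum of the codimensions of these two subspaces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hankel}]
Let $M$ be the faithful module and let $s\geq1$. The algebra $A^{\otimes 2s}$ acts faithfully on $M^{\otimes 2s}$, because $\End(M)^{\otimes 2s}=\End(M^{\otimes 2s})$. The matrix $(\Phi\otimes\Phi^\top)^{\otimes s}$ is square of size $(tt')^s$, and its Hankel form has rank $(\rk H_\Phi)^{2s}$. By Lemma~\ref{lem:weak},
\[
(\rk H_\Phi)^{2s}\le 2\,(tt')^s\,n^{2s}.
\]
We take $2s$-th roots and let $s$ tend to infinity.
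\end{proof}

\begin{corollary}\label{cor:gor}
Suppose that $A$ has a faithful module of dimension $n$. Let $N$ be an $A$-module generated by $t$ elements, whose dual is generated by $t'$ elements. Then $\dim N\le\sqrt{tt'}\,n$. In particular, every Gorenstein quotient of $A$ has dimension at most $n$.
\end{corollary}

\begin{proof}
Let $e_1,\dots,e_t$ generate $N$, let $\lambda_1,\dots,\lambda_{t'}$ generate $N^*$, and set $\varphi_{ij}(u):=\lambda_j(ue_i)$. Then $H_\Phi$ is the pullback of the duality pairing along the surjections $A^{\oplus t}\to N$ and $A^{\oplus t'}\to N^*$. So it has rank $\dim N$. For a Gorenstein quotient we can take $t=t'=1$.
\end{proof}

\section{Null pairs and width}\label{sec:width}

Theorem~\ref{thm:hankel} is one inequality for each shape $t\times t'$, and different shapes detect different parts of $A$. In this section we show that the contributions of these parts add up. Throughout the section, $k$ is algebraically closed.

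\begin{definition}\label{def:width}
A \emph{null pair} of $A$ is a pair of ideals $(I,I')$ such that $II'=0$. For a real number $\sigma>0$, let
\[
\nu_A(\sigma):=\min\big\{\sigma^{-1}\dim A/I+\sigma\dim A/I' \;:\; (I,I')\text{ is a null pair}\big\}.
\]
The \emph{width} of $A$ is
\[
w(A):=\frac12\int_0^\infty\nu_A(\sigma)\,\frac{d\sigma}{\sigma}.
\]
\end{definition}

\begin{remark}
The function $\nu_A$ is the minimum of finitely many continuous functions. The pairs $(A,0)$ and $(0,A)$ show that $\nu_A(\sigma)\le\min(\sigma,\sigma^{-1})\dim A$, so the integral converges. We will often use that, for $p,q>0$,
\begin{equation}\label{eq:integral}
\frac12\int_0^\infty\min(p\,\sigma^{-1},\,q\,\sigma)\,\frac{d\sigma}{\sigma}=\sqrt{pq}.
\end{equation}
\end{remark}

\begin{theorem}\label{thm:width}
If $A$ has a faithful module of dimension $n$, then $w(A)\le n$.
\end{theorem}

\begin{example}[Cont.~Example~\ref{ex:1}]\label{ex:2}
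Let $\m$ be the maximal ideal of $A_h$. The maximal null pairs are $(A_h,0)$, $(0,A_h)$ and $(\m,\m)$. Hence
\[
\nu_{A_h}(\sigma)=\min(\sigma^{-1},h^2\sigma)+\min(h^2\sigma^{-1},\sigma),
\]
and $w(A_h)=2h$ by \eqref{eq:integral}. So Theorem~\ref{thm:width} is an equality for these algebras.
\end{example}

Before proving the theorem, we split the multiplication of $A$ into blocks on which some Hankel form is nondegenerate.

\subsection{The slope filtration}

The next lemma is the Harder--Narasimhan filtration of the multiplication map. We include its short construction.

\begin{lemma}\label{lem:HN}
There are decompositions $A=U_1\oplus\dots\oplus U_r=V_1\oplus\dots\oplus V_r$ into nonzero subspaces, of dimensions $p_i:=\dim U_i$ and $q_i:=\dim V_i$, with the following properties.
\begin{itemize}
\item[i)] $U_iV_j=0$ for $i>j$.
\item[ii)] If $U\subset U_i$ and $V\subset V_i$ are subspaces with $UV=0$, then $\dim U/p_i+\dim V/q_i\le1$.
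\item[iii)] $w(A)\le\sum_{i=1}^r\sqrt{p_iq_i}$.
\end{itemize}
\end{lemma}

\begin{proof}
We construct ideals $0=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_r=A$. Given $F_{i-1}\ne A$, consider the ideals $F\supsetneq F_{i-1}$ that minimize
\[
\rho_i(F):=\frac{\dim(\Ann F_{i-1}/\Ann F)}{\dim (F/F_{i-1})},
\]
and let $F_i$ be one of largest dimension. Let $U_i$ be a complement of $\Ann F_i$ in $\Ann F_{i-1}$, and let $V_i$ be a complement of $F_{i-1}$ in $F_i$. As $\Ann F_0=A$ and $\Ann F_r=0$, we get two decompositions of $A$, and they satisfy i).

We have $p_1>0$ because $1\notin\Ann F_1$. By the choice of $F_i$,
\[
\frac{p_i+p_{i+1}}{q_i+q_{i+1}}=\rho_i(F_{i+1})>\rho_i(F_i)=\frac{p_i}{q_i}.
\]
So the slopes $p_i/q_i$ increase with $i$. In particular, all the $p_i$ are positive.

To prove ii), we may assume that $V\ne0$. The ideal $F:=F_{i-1}+AV$ is contained in $F_i$, and it is annihilated by $\Ann F_i\oplus U$. Using $\rho_i(F)\ge p_i/q_i$, we obtain
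\[
p_i-\dim U\ \ge\ \dim(\Ann F_{i-1}/\Ann F)\ \ge\ \frac{p_i}{q_i}\dim (F/F_{i-1})\ \ge\ \frac{p_i}{q_i}\dim V .
\]

To prove iii), fix $\sigma$ and let $j\in\{0,\dots,r\}$ be the number of slopes that are at most $\sigma^2$. The null pair $(\Ann F_j,F_j)$ gives
\[
\nu_A(\sigma)\le\sigma^{-1}\sum_{i\le j}p_i+\sigma\sum_{i>j}q_i=\sum_{i=1}^r\min(p_i\sigma^{-1},q_i\sigma).
\]
We integrate and apply \eqref{eq:integral}.
\end{proof}

We need the following known result. It combines King's criterion for semistability \cite{King} with the description of semi-invariants of quivers as determinants \cite{DW,DZ,SvdB}; see also \cite[Theorem~1.4]{GGOW} and \cite{IQS}. It holds in every characteristic.

\begin{theorem}\label{thm:nc}
Let $W,W'$ be vector spaces of the same finite dimension $N$ over an algebraically closed field, and let $\mathcal H$ be a linear space of bilinear forms on $W\times W'$. Suppose that $\dim U+\dim V\le N$ whenever all the forms in $\mathcal H$ vanish on a product of subspaces $U\times V$. Then, for some $e\ge1$, there is an $e\times e$ matrix $(H_{ij})$ with entries in $\mathcal H$ such that the form $\sum_{i,j}H_{ij}(u_i,v_j)$ on $W^{\oplus e}\times W'^{\oplus e}$ is nondegenerate.
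\end{theorem}

\begin{lemma}\label{lem:blocks}
For each $i$, there are an integer $e_i\ge1$ and an $e_iq_i\times e_ip_i$ matrix $\Phi_i$ with entries in $A^*$ such that $H_{\Phi_i}$ is nondegenerate on $U_i^{\oplus e_iq_i}\times V_i^{\oplus e_ip_i}$.
\end{lemma}

\begin{proof}
The spaces $W:=U_i^{\oplus q_i}$ and $W':=V_i^{\oplus p_i}$ have dimension $p_iq_i$. Let $\mathcal H$ consist of the restrictions to $W\times W'$ of the Hankel forms of all $q_i\times p_i$ matrices. Suppose that they all vanish on $\widetilde U\times\widetilde V$. Let $U\subset U_i$ be the span of all the coordinates of all the elements of $\widetilde U$, and define $V\subset V_i$ in the same way. Using matrices with a single nonzero entry, we see that $UV=0$. By Lemma~\ref{lem:HN} ii),
\[
\dim\widetilde U+\dim\widetilde V\le q_i\dim U+p_i\dim V\le p_iq_i .
\]
So Theorem~\ref{thm:nc} applies. It gives an $e_i\times e_i$ array of $q_i\times p_i$ matrices, which is the required $\Phi_i$.
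\end{proof}

The matrices $\Phi_i$ have different shapes, so we cannot combine them directly. In a tensor power of $A$, however, many blocks have the same shape.

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Fix $s\ge1$ and nonnegative integers $s_1,\dots,s_r$ with sum $s$. Let $\mathcal W$ be the set of words $\alpha\in\{1,\dots,r\}^s$ in which each letter $i$ occurs $s_i$ times, and put
\[
P:=\prod_i p_i^{s_i},\qquad Q:=\prod_i q_i^{s_i},\qquad E:=\prod_i e_i^{s_i}.
\]
For $\alpha\in\mathcal W$, consider the subspaces of $A^{\otimes s}$
\[
U_\alpha:=U_{\alpha_1}\otimes\dots\otimes U_{\alpha_s},\qquad V_\alpha:=V_{\alpha_1}\otimes\dots\otimes V_{\alpha_s}.
\]
They have dimensions $P$ and $Q$, and the sums $\sum_\alpha U_\alpha$ and $\sum_\alpha V_\alpha$ are direct. Two different words $\alpha,\beta\in\mathcal W$ have the same sum of letters, so $\alpha_l>\beta_l$ for some $l$. By Lemma~\ref{lem:HN} i),
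\begin{equation}\label{eq:diagonal}
U_\alpha V_\beta=0\qquad\text{for all }\alpha\ne\beta\text{ in }\mathcal W .
\end{equation}

Consider the vector space of all $EQ\times EP$ matrices $\Phi$ with entries in $(A^{\otimes s})^*$. For $\alpha\in\mathcal W$, the condition that $H_\Phi$ be nondegenerate on $U_\alpha^{\oplus EQ}\times V_\alpha^{\oplus EP}$ is Zariski open. By Lemma~\ref{lem:blocks}, it is satisfied by $\Phi_{\alpha_1}\otimes\dots\otimes\Phi_{\alpha_s}$. As $k$ is infinite, some $\Phi$ satisfies it for all $\alpha\in\mathcal W$ at once. By \eqref{eq:diagonal}, the restriction of $H_\Phi$ to
\[
\bigoplus_{\alpha\in\mathcal W}U_\alpha^{\oplus EQ}\times\bigoplus_{\alpha\in\mathcal W}V_\alpha^{\oplus EP}
\]
is block diagonal, with $|\mathcal W|$ nondegenerate blocks of size $EPQ$. The algebra $A^{\otimes s}$ has a faithful module of dimension $n^s$, so Theorem~\ref{thm:hankel} gives
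\[
|\mathcal W|\,EPQ\le\rk H_\Phi\le E\sqrt{PQ}\;n^s .
\]
In other words,
\[
\binom{s}{s_1,\dots,s_r}\prod_{i=1}^r\big(\sqrt{p_iq_i}\big)^{s_i}\le n^s .
\]
There are at most $(s+1)^r$ choices of $(s_1,\dots,s_r)$. Summing over them, we get
\[
\Big(\sum_{i=1}^r\sqrt{p_iq_i}\Big)^s\le(s+1)^r\,n^s .
\]
Letting $s$ tend to infinity gives $\sum_i\sqrt{p_iq_i}\le n$. We conclude by Lemma~\ref{lem:HN} iii).
\end{proof}

\section{Dimension bounds}\label{sec:bounds}

We now prove our main result. Recall the constants $c_d$ from \eqref{eq:cd}.

\begin{theorem}\label{thm:main}
Let $k$ be any field, let $d\ge2$, and let $X_1,\dots,X_d$ be commuting $n\times n$ matrices over $k$. Then
\[
\dim k[X_1,\dots,X_d]<c_d\,n .
\]
In particular, three commuting $n\times n$ matrices generate an algebra of dimension at most $2n-1$.
\end{theorem}

By Theorem~\ref{thm:width}, it remains to show that the two ideals of a null pair cannot both have small colength. We do so by counting standard monomials.

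\begin{lemma}\label{lem:BM}
Let $k$ be any field, let $d\geq1$, and let $\fa,\fb\subset S$ be ideals of finite colength. For every $0<\theta<1$,
\[
\dim S/\fa\fb\ \le\ \theta^{1-d}\dim S/\fa+(1-\theta)^{1-d}\dim S/\fb .
\]
\end{lemma}

\begin{proof}
Call \emph{staircase region} a finite union of orthants $z+\RR_{\ge0}^d$, with $z\in\RR^d_{\ge0}$, whose complement in $\RR^d_{\ge0}$ is bounded. For such a region $E$, let $v(E)$ be the volume of this complement. We claim that, for staircase regions $E$ and $F$, the staircase region $G:=\theta E+(1-\theta)F$ satisfies
\begin{equation}\label{eq:convex}
v(G)\le\theta\,v(E)+(1-\theta)\,v(F).
\end{equation}

For $d=1$ equality holds. Let $d\ge2$. For $\tau\ge0$, the slice $E_\tau:=\{z:(z,\tau)\in E\}$ is a staircase region in $\RR^{d-1}_{\geq 0}$. The functions
\[
f(\tau):=v(E_\tau),\qquad g(\tau):=v(F_\tau),\qquad h(\tau):=v(G_\tau)
\]
are nonincreasing, right-continuous step functions that vanish for large $\tau$. The slice of $G$ at height $\theta\tau+(1-\theta)\tau'$ contains $\theta E_\tau+(1-\theta)F_{\tau'}$. By induction on $d$,
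\[
h\big(\theta\tau+(1-\theta)\tau'\big)\le\max\big(f(\tau),g(\tau')\big).
\]
For $c>0$, write $\{f>c\}=[0,\tau_c)$ and $\{g>c\}=[0,\tau'_c)$. Then $f(\tau_c)\le c$ and $g(\tau'_c)\le c$, so the interval $\{h>c\}$ has length at most $\theta\tau_c+(1-\theta)\tau'_c$. Integrating over $c$ gives $\int h\le\theta\int f+(1-\theta)\int g$, which is \eqref{eq:convex}.

Now fix a monomial order. Passing to initial ideals preserves colengths, and we have $\ini(\fa)\ini(\fb)\subset\ini(\fa\fb)$. So we may assume that $\fa$ and $\fb$ are monomial. Let $E(\fa)$ be the union of the orthants $z+\RR_{\geq 0}^d$ for $x^z\in\fa$. Its complement consists of one unit cube for each standard monomial, so $v(E(\fa))=\dim S/\fa$. Moreover, $E(\fa\fb)=E(\fa)+E(\fb)$. The lemma is \eqref{eq:convex} for $E=\theta^{-1}E(\fa)$ and $F=(1-\theta)^{-1}E(\fb)$.
\end{proof}

\begin{proposition}\label{prop:dimwidth}
If $k$ is algebraically closed and $A$ is generated by $d\ge2$ elements, then $\dim A<c_d\,w(A)$.
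\end{proposition}

\begin{proof}
Write $A=S/J$ and $\kappa:=(d-1)/2$. We parametrize $\sigma\in(0,\infty)$ by $\theta\in(0,1)$, setting
\begin{equation}\label{eq:param}
\sigma=\Big(\frac{\theta}{1-\theta}\Big)^{\kappa},\qquad\text{so that}\qquad\frac{d\sigma}{\sigma}=\frac{\kappa\,d\theta}{\theta(1-\theta)} .
\end{equation}
Let $(I,I')$ be a null pair and let $\fa,\fb\subset S$ be the preimages of $I,I'$. Then $\fa\fb\subset J$, so $\dim A\le\dim S/\fa\fb$. Multiplying the inequality of Lemma~\ref{lem:BM} by $(\theta(1-\theta))^\kappa$, we get
\[
(\theta(1-\theta))^\kappa\dim A\le\sigma^{-1}\dim A/I+\sigma\dim A/I' .
\]
Hence
\begin{equation}\label{eq:nulower}
\nu_A(\sigma)\ge(\theta(1-\theta))^\kappa\dim A=\sigma\,(1-\theta)^{2\kappa}\dim A .
\end{equation}
For small $\sigma$, the minimum defining $\nu_A$ is attained at $(A,0)$. There $\nu_A(\sigma)=\sigma\dim A$, and \eqref{eq:nulower} is strict. Integrating, we obtain
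\[
\frac{w(A)}{\dim A}>\frac\kappa2\int_0^1(\theta(1-\theta))^{\kappa-1}\,d\theta=\frac{\kappa\,\Gamma(\kappa)^2}{2\,\Gamma(2\kappa)}=\frac{\Gamma(\kappa+1)^2}{\Gamma(2\kappa+1)}=\frac1{c_d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Extending scalars does not change the dimension of the algebra $A$ generated by the matrices, so we may assume that $k$ is algebraically closed. By Proposition~\ref{prop:dimwidth} and Theorem~\ref{thm:width}, $\dim A<c_d\,w(A)\le c_d\,n$. Finally, $c_3=2$.
\end{proof}

\begin{example}[Cont.~Example~\ref{ex:2}]\label{ex:4}
The algebra $A_2^{\otimes j}$ is generated by $4j$ commuting matrices of size $4^j$, and it has dimension $5^j$. So the best constant for $d$ matrices is at least $(5/4)^{\lfloor d/4\rfloor}$. Our upper bound $c_d$ is asymptotic to $2^d/\sqrt{2\pi d}$.
\end{example}

The tensor power argument needs a ground field. For arbitrary local rings, Theorem~\ref{thm:fiber} and Lemma~\ref{lem:BM} suffice to answer Bergman's question.

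\begin{theorem}\label{thm:local}
Let $R$ be a local ring whose maximal ideal is generated by $d\geq1$ elements, and let $M$ be an $R$-module of finite length. Then
\[
\ell(R/\Ann M)\le 2^d\,\ell(M).
\]
\end{theorem}

\begin{proof}
We may assume that $M\neq0$. The ring $A:=R/\Ann M$ is Artinian local; let $\m$ be its maximal ideal. Consider the ideal of recurrences $\cK\subset A[\y]$ of $M$, and the localization $A':=A[\y]_{\m A[\y]}$. The ring $A'$ is flat over $A$ and has maximal ideal $\m A'$, so extension of scalars to $A'$ preserves lengths. By Theorem~\ref{thm:fiber}, the ideal $I:=\cK A'$ satisfies $I^2=0$. Also, $A'/I$ embeds in $M\otimes_AA'$, so $\ell(A'/I)\le\ell(M)$.

The associated graded ring of $A'$ has the form $K[x_1,\dots,x_d]/J$, where $K$ is the residue field of $A'$. Let $\fa/J$ be the ideal of initial forms of $I$. Then $J$ has colength $\ell(A')=\ell(A)$, the ideal $\fa$ has colength $\ell(A'/I)$, and $\fa^2\subset J$. Lemma~\ref{lem:BM}, with $\fb=\fa$ and $\theta=1/2$, gives $\ell(A)\le2^d\,\ell(A'/I)$.
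\end{proof}

\subsubsection*{Bounds in terms of the socle}
The width can also be estimated without reference to the number of generators of $A$. Recall that, if $A$ is local, the minimal number of generators of the $A$-module $A^*$ is the dimension of the socle of $A$ over the residue field.

\begin{theorem}\label{thm:type}
Let $k$ be any field. If $A$ has a faithful module of dimension $n$ and $A^*$ is generated by $t$ elements, then
\[
\dim A\le\frac{t+1}{2\sqrt t}\;n .
\]
Equality holds for $A=A_h$, where $t=h^2$ and $n=2h$.
\end{theorem}

\begin{proof}
We may assume that $k$ is algebraically closed. Let $D:=\dim A$. For a null pair $(I,I')$, put $a:=\dim A/I$ and $b:=\dim A/I'$. The dual of $I$ is a quotient of $A^*$ that is annihilated by $I'$. Hence $D-a\le tb$, and by symmetry $D-b\le ta$. These inequalities and $a,b\geq0$ define a polyhedron whose vertices are among $(D,0)$, $(0,D)$ and $(\frac{D}{t+1},\frac{D}{t+1})$. Therefore
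\begin{align*}
\nu_A(\sigma)&\ge D\,\min\Big(\sigma^{-1},\ \sigma,\ \frac{\sigma^{-1}+\sigma}{t+1}\Big)\\
&=\frac{D}{t+1}\Big(\min(\sigma^{-1},t\sigma)+\min(t\sigma^{-1},\sigma)\Big).
\end{align*}
By \eqref{eq:integral}, $w(A)\ge 2\sqrt t\,D/(t+1)$, and we apply Theorem~\ref{thm:width}.
\end{proof}

\section{Dimension bounds and Gr\"obner bases}\label{sec:grobner}

We return to the systems of Section~\ref{sec:fiber}. In \cite{BBCT}, a Gr\"obner basis of the dehomogenization of $J_b$ is computed by running the FGLM algorithm \cite{FGLM} on matrices in place of vectors. The cost depends on the number of standard monomials, which we can now bound.

\begin{corollary}
Let $d\ge2$, let $(a,b)$ be an admissible bidegree of $\cI\subset k[x_0,\dots,x_d,\y]$ with admissible form $x_0$, and suppose that $N:=\HF_{R/\cI}(a,b)>0$. Then the dehomogenization of $J_b$ has colength smaller than $c_dN$. Given the multiplication maps, FGLM computes its Gr\"obner basis, for any monomial order, in $O(d\,c_d^2\,N^4)$ arithmetic operations.
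\end{corollary}

\begin{proof}
The colength $D$ is the dimension of the algebra generated by the multiplication maps, so $D<c_dN$ by Theorem~\ref{thm:main}. The algorithm examines at most $dD+1$ monomials. For each one, it performs one product of $N\times N$ matrices and one reduction against at most $D$ vectors of length $N^2$. The total cost is $O(dD(N^3+DN^2))$.
\end{proof}

With Schur's bound $D\le N^2/4+1$, the same count gives $O(dN^6)$. By Proposition~\ref{prop:realize}, Gerstenhaber's problem asks whether $D\le N$ for all such systems on $\mathbb P^3\times\mathbb P^m$.

\begin{remark}
The constant $c_d$ in Proposition~\ref{prop:dimwidth} is optimal. Indeed, let $\m=\langle x_1,\dots,x_d\rangle$ and $A=S/\m^s$, with $s\to\infty$. For $j=\lfloor\theta s\rfloor$, the images of $\m^j$ and $\m^{s-j}$ form a null pair. Their colengths are asymptotic to $\theta^d\dim A$ and $(1-\theta)^d\dim A$. With $\sigma$ as in \eqref{eq:param}, we have
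\[
\sigma^{-1}\theta^d+\sigma(1-\theta)^d=(\theta(1-\theta))^\kappa .
\]
So $w(A)/\dim A$ tends to $1/c_d$, by \eqref{eq:nulower} and dominated convergence. To lower the factor $2$ for three matrices, one therefore needs a lower bound on $n$ that is stronger than the width.
\end{remark}

\end{document}
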